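\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Nn}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\proof}{\noindent{\sl Proof.\/}\ }
\newcommand{\finprf}{\unskip\null\hfill$\square$\vskip 0.3cm}

\begin{document}
\title{\sl Gradient corrections in Lieb-Thirring type inequalities\\ and semiclassical constants in large dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\sl
We sharpen and extend an inequality of Dolbeault, Felmer, Loss and Paturel for the eigenvalues $\lambda_i(V)$ of $-\Delta+V$. In every dimension, if $\gamma>d/2$ and $u$ is a positive function for which the bracket below is positive, then
$$
\sum_i\lambda_i(V)^{-\gamma}\le\mathcal C(\gamma)\int_{\R^d}\Big(V-\frac13\,\frac{\Delta u}u\Big)^{\frac d2-\gamma}dx\eqno(*)
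$$
with the semiclassical constant $\mathcal C(\gamma)$. The known inequality is the case $u=1$. The coefficient $1/3$ is optimal in the underlying bound on the heat trace.

We then use this correction to prove that, for every nonincreasing $F$ vanishing at $+\infty$,
$$
\sum_iF(\lambda_i(V))\le(1+\varepsilon_d)\iint_{\R^d\times\R^d}F\big(|\xi|^2+V(x)\big)\,\frac{dx\,d\xi}{(2\pi)^d}\eqno(**)
$$
where $\varepsilon_d\le C\,(\log d/d)^{1/4}$, and $\varepsilon_d\le C\log d/d$ if $F$ is convex. Thus the optimal Cwikel-Lieb-Rozenblum and Lieb-Thirring constants, divided by their semiclassical values, tend to $1$ as $d\to\infty$. The best previous upper bounds for these limits were about $5.34$ and $1.15$. In particular the conjectures of Lieb-Thirring and of P\'olya hold asymptotically in large dimensions.
\end{abstract}

\noindent{\small{\bf AMS MSC (2020).} Primary: 35P15, 81Q10; Secondary: 26D15, 35J10, 35P20}

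\section{Introduction}

Given an open set $\Omega\subset\R^d$ and a real potential $V\in L^1_{\rm loc}(\Omega)$, let $\lambda_1(V)\le\lambda_2(V)\le\ldots$ be the min-max values of the form $\int(|\nabla\psi|^2+V|\psi|^2)\,dx$ on $C_c^\infty(\Omega)$. Below the essential spectrum, they are the Dirichlet eigenvalues of $-\Delta+V$. We take $\Omega=\R^d$ unless another set is mentioned. With $s_-=\max(-s,0)$, the {\sl Lieb-Thirring inequality\/} \cite{LT} reads
\begin{equation}\label{LT}
\sum_i\lambda_i(V)_-^\gamma\le R_{\gamma,d}\,L_{\gamma,d}\int_{\R^d}V_-^{\gamma+\frac d2}dx\,,\qquad L_{\gamma,d}:=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+\frac d2)}\,.
\end{equation}
Here $L_{\gamma,d}$ is the semiclassical constant and $R_{\gamma,d}\ge1$ is the optimal excess factor. For $\gamma=0$ and $d\ge3$, the left side counts the negative eigenvalues and \eqref{LT} is the Cwikel-Lieb-Rozenblum inequality; see \cite{FLW} for a general account.

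Laptev and Weidl \cite{LW} proved that $R_{\gamma,d}=1$ if $\gamma\ge3/2$, while $R_{\gamma,d}>1$ if $\gamma<1$ \cite{HR}. The one-dimensional problem has recently been settled, by Read and Schulz \cite{RS} for $\gamma=1$ and in \cite{OAI} for $1/2<\gamma<3/2$. The {\sl Lieb-Thirring conjecture\/} that $R_{1,d}=1$ for $d\ge3$ is open. To our knowledge, the best available bounds are
\begin{equation}\label{records}
R_{1,d}\le\frac2{\sqrt3}\approx1.155\,,\qquad\limsup_{d\to\infty}R_{0,d}\le5.3429\,.
\end{equation}
The first one is in \cite{RS}. The second one is due to Carvalho Corso and Ried \cite{CR}, who optimized the method of \cite{HKRV}. The ratio of the dual, kinetic constants is $R_{1,d}^{-2/d}$. Its convergence to $1$, noted in \cite{FHJN}, does not determine the limit of $R_{1,d}$.

\medskip For confining potentials, Dolbeault, Felmer, Loss and Paturel \cite{DFLP} proved that
\begin{equation}\label{DFLP}
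\sum_i\lambda_i(V)^{-\gamma}\le\mathcal C(\gamma)\int_{\R^d}V^{\frac d2-\gamma}dx\,,\qquad\mathcal C(\gamma):=\frac{\Gamma(\gamma-\frac d2)}{(4\pi)^{d/2}\,\Gamma(\gamma)}\,,
\end{equation}
if $V\ge0$ and $\gamma>d/2$, and that $\mathcal C(\gamma)$ is sharp. More generally, they bounded $\sum_iF(\lambda_i(V))$ by $\int G(V)\,dx$, where
\begin{equation}\label{G}
G(s):=\int_{\R^d}F(|\xi|^2+s)\,\frac{d\xi}{(2\pi)^d}\,,
\end{equation}
when $F$ is the Laplace transform of a nonnegative function. We improve these results in two ways. The first is a gradient correction which leaves the constant unchanged.

\begin{thm}\label{T1}
Let $d\ge1$, let $\Omega\subset\R^d$ be open, and let $V\in L^1_{\rm loc}(\Omega)$ be locally bounded from below. For a positive function $u\in C^2(\Omega)$, set $V_u:=V-\frac13\,\Delta u/u$. Then for all $t>0$,
\begin{equation}\label{heat}
\sum_ie^{-t\lambda_i(V)}\le(4\pi t)^{-\frac d2}\int_\Omega e^{-tV_u}\,dx\,,
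\end{equation}
and $1/3$ cannot be replaced by a larger number in \eqref{heat}. If $V_u>0$ a.e.\ and $\gamma>d/2$, then
\begin{equation}\label{power}
\sum_i\lambda_i(V)^{-\gamma}\le\mathcal C(\gamma)\int_\Omega V_u^{\frac d2-\gamma}\,dx\,.
\end{equation}
\end{thm}

For $u=1$, \eqref{heat} is the Golden-Thompson inequality and \eqref{power} is \eqref{DFLP}. If $u$ is a landscape function \cite{FM}, normalized by $-\frac13\Delta u+Vu=1$, the right side of \eqref{power} is $\mathcal C(\gamma)\int u^{\gamma-d/2}dx$. This gives information even if $V$ vanishes on an open set. Bounds by landscape functions with non-sharp constants can be found in \cite{BFS}. The number $1/3$ is familiar from the formal gradient expansion at high temperature \cite{Perrot}. Gradient terms also occur in the inequalities of Nam \cite{Nam} and of Seiringer and Solovej \cite{SS}, but as errors, with the opposite sign.

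The second improvement, which is our main result, removes all restrictions on $F$ except monotonicity.

\begin{thm}\label{T2}
There is an absolute constant $C$ with the following property. Let $d\ge3$, $V\in L^1_{\rm loc}(\R^d)$, and let $F:\R\to[0,\infty)$ be nonincreasing and right-continuous, with $F(+\infty)=0$. With $G$ as in \eqref{G},
\[
\sum_iF(\lambda_i(V))\le(1+\varepsilon_d)\int_{\R^d}G(V)\,dx\,,
\]
where
\[
{\rm(i)}\quad\varepsilon_d=C\Big(\frac{\log d}d\Big)^{1/4}\ \mbox{in general},\qquad{\rm(ii)}\quad\varepsilon_d=C\,\frac{\log d}d\ \mbox{if $F$ is convex}.
\]
In particular, $\lim_{d\to\infty}R_{\gamma,d}=1$ uniformly in $\gamma\ge0$.
\end{thm}

Such an $F$ is a superposition, with a nonnegative measure, of the functions $\mathbf 1_{\{s<\lambda\}}$, and of the functions $(s-\lambda)_-$ if it is convex. So (i) amounts to a bound on $R_{0,d}$ and (ii) to a bound on $R_{1,d}$, as in \cite{AL}. Since these numbers are finite, only large $d$ has to be considered.

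Theorem~\ref{T2} replaces both numbers in \eqref{records} by the optimal value $1$ in the limit. The factor $1+\varepsilon_d$ cannot be dropped in (i). To drop it in (ii) is the Lieb-Thirring conjecture, which we do not prove in any fixed dimension. We have not computed $C$, and we do not claim that the rates are optimal.

The mechanism is the following. In large dimensions the kinetic energy is shared among $d$ directions. If the semiclassical bound is nearly saturated, the gradient correction forces $\int|\nabla\sqrt\rho|^2dx$, where $\rho$ is the density, to be comparable with the share of only a few directions. So $\rho$ varies slowly along most directions. Three or four such directions can be treated classically, which raises $\gamma$ to the range covered by \cite{LW}.

\medskip Theorem~\ref{T1} is proved in Section~\ref{S2}, together with a variant for Riesz means. Section~\ref{S3} contains the proof of Theorem~\ref{T2}~(i) and some examples, including P\'olya's conjecture. In Section~\ref{S4} we pass to inequalities for systems of functions. There we prove Theorem~\ref{T2}~(ii), show that $R_{1,d}<2/\sqrt3$ for every $d\ge5$, and improve the logarithmic Sobolev inequality of \cite{DFLP}. Throughout, $C$ denotes absolute constants, which in particular do not depend on $d$.

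\section{Proof of Theorem \ref{T1}}\label{S2}

We start from two known inequalities.

\begin{thm}\label{Known}{\rm\cite{Golden,Thompson,Symanzik,LW}}
Let $d\ge1$ and $F(s)=e^{-s}$, or $F(s)=s_-^\gamma$ with $\gamma\ge3/2$. If $V\in L^1_{\rm loc}(\R^d)$ is bounded from below and $\alpha>0$, then
\[
\tr F(-\alpha\Delta+V)\le\alpha^{-\frac d2}\int_{\R^d}G(V)\,dx\,.
\]
Here $G(s)=(4\pi)^{-d/2}e^{-s}$ and $G(s)=L_{\gamma,d}\,s_-^{\gamma+d/2}$ respectively.
\end{thm}

Stubbe \cite{Stubbe} showed, using the sum rules of \cite{HS}, that $\alpha^{d/2}\,\tr F(-\alpha\Delta+V)$ is nonincreasing in $\alpha$ for $F(s)=e^{-s}$ and $F(s)=s_-^\gamma$, $\gamma\ge2$. We show that the remainder in his argument controls a gradient term.

\begin{thm}\label{T3}
Let $F(s)=e^{-s}$ and $\theta=1/3$, or $F(s)=s_-^3$ and $\theta=1/6$. With $\Omega$, $V$ and $u$ as in Theorem~\ref{T1},
\[
\sum_iF(\lambda_i(V))\le\int_\Omega G\Big(V-\theta\,\frac{\Delta u}u\Big)\,dx\,.
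\]
\end{thm}

\proof {\sl Step 1: a two-point inequality.} For $\lambda_j\ne\lambda_k$, write $\nu_j=-F'(\lambda_j)$ and $\bar\nu_{jk}=(F(\lambda_j)-F(\lambda_k))/(\lambda_k-\lambda_j)$. We claim that
\begin{equation}\label{two}
\frac{\nu_j+\nu_k}2-\bar\nu_{jk}\ge\theta\,\frac{(\nu_j-\nu_k)^2}{2\,(\nu_j+\nu_k)}\,,
\end{equation}
with $0/0=0$. For $F(s)=e^{-s}$, put $y=\tanh(|\lambda_j-\lambda_k|/2)$. After division by $(\nu_j+\nu_k)/2$, \eqref{two} becomes $1-y/\operatorname{artanh}y\ge y^2/3$. This holds because
\[
\operatorname{artanh}y=\sum_{n\ge0}\frac{y^{2n+1}}{2n+1}\ge\sum_{n\ge0}\frac{y^{2n+1}}{3^n}=\frac y{1-y^2/3}\,.
\]
For $F(s)=s_-^3$, put $a=(\lambda_j)_-$ and $b=(\lambda_k)_-$. Then $\bar\nu_{jk}\le a^2+ab+b^2$, so the left side of \eqref{two} is at least $(a-b)^2/2$. The right side is at most $3\theta\,(a-b)^2$.

\smallskip{\sl Step 2: smooth data on $\R^d$.} Let $U$ be smooth and equal to a positive multiple of $1+|x|^2$ outside a compact set. Let $\phi\in C_c^\infty(\R^d)$ and $q_\phi:=\Delta\phi+|\nabla\phi|^2=e^{-\phi}\Delta e^\phi$. For $\alpha>0$, set
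\[
H_\alpha:=\alpha\,(-\Delta+\theta\,q_\phi)+U\,,\qquad Z(\alpha):=\tr F(H_\alpha)\,.
\]
The operator $H_\alpha$ has an orthonormal basis of real Schwartz eigenfunctions $\psi_j$, with eigenvalues $\lambda_j$. Let $\rho=\sum_j\nu_j\psi_j^2$. The function $Z$ is finite and convex, hence locally Lipschitz. By Peierls' inequality, at each point of differentiability,
\[
Z'(\alpha)=-\sum_j\nu_j\int|\nabla\psi_j|^2dx-\theta\int\rho\,q_\phi\,dx\,.
\]
Define the vectors
\[
D_{jk}=\int\psi_j\nabla\psi_k\,dx\,,\qquad X_{jk}=\int x\,\psi_j\psi_k\,dx\,,\qquad\Phi_{jk}=\int\psi_j\psi_k\nabla\phi\,dx\,.
\]
The first is antisymmetric in $(j,k)$ and the other two are symmetric. The double series below converge absolutely, since $\|x\psi_j\|_2^2+\|\nabla\psi_j\|_2^2=O(1+|\lambda_j|)$.

From $[H_\alpha,x]=-2\alpha\nabla$ we get $2\alpha D_{jk}=(\lambda_k-\lambda_j)X_{jk}$. In particular $D_{jk}=0$ if $\lambda_j=\lambda_k$, and such pairs are omitted from sums containing $D_{jk}$. Also $d=-2\int\psi_j\,x\cdot\nabla\psi_j\,dx=2\sum_kX_{jk}\cdot D_{jk}$. Multiplying by $F(\lambda_j)$, summing and symmetrizing, we obtain
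\[
\frac d2\,Z(\alpha)=\alpha\sum_{j,k}\bar\nu_{jk}\,|D_{jk}|^2\,.
\]
By Parseval's identity,
\[
\sum_j\nu_j\int|\nabla\psi_j|^2dx=\sum_{j,k}\frac{\nu_j+\nu_k}2\,|D_{jk}|^2\,,
\]
and
\begin{align*}
-\int\rho\,q_\phi\,dx&=\int\big(\nabla\rho\cdot\nabla\phi-\rho\,|\nabla\phi|^2\big)\,dx\\
&=\sum_{j,k}\Big((\nu_j-\nu_k)\,D_{kj}\cdot\Phi_{jk}-\frac{\nu_j+\nu_k}2\,|\Phi_{jk}|^2\Big)\le\sum_{j,k}\frac{(\nu_j-\nu_k)^2}{2\,(\nu_j+\nu_k)}\,|D_{jk}|^2\,.
\end{align*}
The last estimate is the usual comparison of classical and quantum Fisher information \cite{BC}. With \eqref{two}, these formulas give $\alpha Z'+\frac d2Z\le0$ a.e., so $\alpha^{d/2}Z(\alpha)$ is nonincreasing. By Theorem~\ref{Known}, $Z(1)\le\int G(U+\alpha\theta q_\phi)\,dx$ for $\alpha<1$. Letting $\alpha\to0$, we find
\begin{equation}\label{smooth}
\tr F(-\Delta+U+\theta\,q_\phi)\le\int_{\R^d}G(U)\,dx\,.
\end{equation}

{\sl Step 3: approximation.} Let $X\subset C_c^\infty(\Omega)$ be a finite-dimensional space, with supports in a compact set $K\subset\Omega$. Let $\mu_i$ be the eigenvalues of the form of $-\Delta+V$ restricted to $X$. Choose $\phi_n\in C_c^\infty(\R^d)$ converging to $\log u$ uniformly on $K$, together with two derivatives. Choose smooth functions $f_n$ on $\R^d$, with a common lower bound, converging to $V-\theta\Delta u/u$ in $L^1(K)$. Set
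\[
U_n=\zeta_nf_n+(1-\zeta_n)\,n\,(1+|x|^2)\,,
\]
where the smooth cut-off $\zeta_n$ equals $1$ on $K$ and vanishes beyond distance $1/n$ from $K$.

Since $G$ is bounded and Lipschitz on each half-line $[-c,\infty)$, we have $\int G(U_n)\,dx\to\int_KG(V-\theta\Delta u/u)\,dx$. Moreover $U_n+\theta q_{\phi_n}\to V$ in $L^1(K)$. So \eqref{smooth} and the min-max principle give $\sum_iF(\mu_i)\le\int_\Omega G(V-\theta\Delta u/u)\,dx$. It remains to take the supremum over $X$.\finprf

\noindent{\sl Proof of Theorem \ref{T1}.\/} Inequality \eqref{heat} follows from Theorem~\ref{T3} by a dilation. As in \cite{DFLP}, we multiply it by $t^{\gamma-1}/\Gamma(\gamma)$ and integrate over $t>0$ to get \eqref{power}.

Now replace $1/3$ by $\theta$ in \eqref{heat}, and take $t=1$, $V=\omega^2|x|^2$ and $u=e^{-\omega^2|x|^2/2}$. As $\omega\to0$, the left and right sides are respectively
\begin{align*}
(2\sinh\omega)^{-d}&=(2\omega)^{-d}\big(1-\tfrac d6\,\omega^2+O(\omega^4)\big)\,,\\
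(2\omega)^{-d}(1-\theta\omega^2)^{-\frac d2}e^{-\theta d\omega^2}&=(2\omega)^{-d}\big(1-\tfrac{\theta d}2\,\omega^2+O(\omega^4)\big)\,.
\end{align*}
Hence $\theta\le1/3$ is necessary.\finprf

For every smooth $V>0$ on $\R^d$ with $V^{d/2-\gamma}\in L^1$, some choice of $u$ makes \eqref{power} strictly better than \eqref{DFLP}. Otherwise the first variation at $u=1$ would vanish. The positive function $V^{d/2-\gamma-1}$ would then be harmonic, hence constant, which contradicts integrability.

\section{Counting eigenvalues in large dimensions}\label{S3}

\subsection{Notations}\label{S31}

Let $\Nn_\Omega(V)$ be the number of indices $i$ with $\lambda_i(V)<0$ on $\Omega$. By the min-max principle, for $0<\kappa<1$,
\begin{equation}\label{split}
\Nn_\Omega\big((1-\kappa)V_1+\kappa V_2\big)\le\Nn_\Omega(V_1)+\Nn_\Omega(V_2)\,.
\end{equation}

We shall localize twice on level sets of a function, an idea used in \cite{SS}. Given $\Lambda>b>0$ and a shift $\beta\in[0,\Lambda)$, let
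\[
J_j=\big(\beta+j\Lambda,\ \beta+(j+1)\Lambda+b\big)\,,\qquad j\in\mathbb Z\,,
\]
and let $O$ be the set of points lying in two of these intervals. Let $\chi_j$ be the Lipschitz function that vanishes outside $J_j$, equals $1$ on $J_j\setminus O$, and is a quarter period of a sine or cosine on the two overlaps. Then
\begin{equation}\label{partition}
\sum_j\chi_j^2=1\,,\qquad\sum_j(\chi_j')^2=\frac{\pi^2}{4b^2}\,\mathbf 1_O\quad\mbox{a.e.}
\end{equation}
A given real number belongs to $O$ for a proportion $b/\Lambda$ of the shifts.

\subsection{Regularization of the potential}

The first lemma replaces $W=-V$ by a smoother function $U$. The error has precisely the form that Theorem~\ref{T1} can absorb.

\begin{lemma}\label{Lreg}
Let $d\ge5$, $\sigma>0$, $s=\sigma d/4$, and $0\le W\in C_c^\infty(\R^d)$, $W\not\equiv0$. There is a positive function $u\in C^2\cap H^2(\R^d)$, tending to $0$ at infinity, such that $U:=u^{4/(d-4)}$ satisfies
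\begin{gather}
W\le U-\sigma\,\frac{\Delta u}u\,,\label{pointwise}\\
\int\big(U^{d/2}+2s\,U|\nabla u|^2+s^2|\Delta u|^2\big)\,dx\le\int W^{d/2}dx\,,\label{energy}\\
\int\frac{|\nabla u|^4}{u^2}\,dx\le9\int|\Delta u|^2dx\,.\label{quartic}
\end{gather}
\end{lemma}

\proof With $p=d/(d-4)$, consider the equation
\[
-s\,\Delta u+u^p=W^{d/4}\quad\mbox{in }\R^d\,.
\]
The function $0$ is a subsolution and $(-s\Delta)^{-1}W^{d/4}=O((1+|x|)^{2-d})$ is a supersolution, so there is a solution between them. It is of class $C^2$, and positive by the strong maximum principle. Since $d\ge5$, both $u$ and $\Delta u$ lie in $L^2\cap L^\infty$. Hence $u\in H^2$ and $\nabla u\in L^\infty$.

Note that $u^p=Uu=U^{d/4}$. By Bernoulli's inequality,
\[
s\,\frac{\Delta u}u=U\big(1-(W/U)^{d/4}\big)\le\frac d4\,(U-W)\,,
\]
which is \eqref{pointwise}. Squaring the equation and integrating gives \eqref{energy}, because $-\int u^p\Delta u\,dx=p\int U|\nabla u|^2dx$ and $p>1$.

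Finally, let $\eta>0$ and $A=\int|\nabla u|^4(u+\eta)^{-2}dx$. An integration by parts and the identity $\|\nabla^2u\|_2=\|\Delta u\|_2$ give
\[
A=\int\frac{|\nabla u|^2\Delta u+2\,\nabla^2u(\nabla u,\nabla u)}{u+\eta}\,dx\le3\,A^{1/2}\,\|\Delta u\|_2\,.
\]
Letting $\eta\to0$ proves \eqref{quartic}.\finprf

\subsection{Bracketing in three directions}

The second lemma combines Weyl's bracketing with the lifting argument of \cite{LW}. The high dimension enters through the choice of the three directions.

\begin{lemma}\label{Lbr}
Let $d\ge5$, $\tau>0$, $\ell\ge1$ and $0\le w\in C_c^2(\R^d)$. If $w^{4/d}>\tau$ on the open set $\Omega$, then
\[
\Nn_\Omega(-w^{4/d})\le\Big(1+\frac C\ell\Big)L_{0,d}\int_{\R^d}\Big(w^2+C\,\frac{\ell^3}\tau\,|\nabla w|^2+C\,\frac{\ell^5}{\tau^2}\,|\Delta w|^2\Big)dx\,.
\]
\end{lemma}

\proof Write $x=(y,z)\in\R^3\times\R^{d-3}$ in an orthonormal frame to be chosen. Tile $\R^3$ by closed cubes $Q$ of side $a=\ell\sqrt{d/\tau}$. Set
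\[
Y_Q(z)=\max_{y\in Q}w(y,z)^{4/d}\,,\qquad\omega_Q=\{z:Y_Q(z)>\tau\}\,.
\]
Let $-e_{Q,i}$ be the negative Dirichlet eigenvalues of $-\Delta_z-Y_Q$ on the bounded open set $\omega_Q$. Since $\Omega\subset\bigcup_QQ\times\omega_Q$, Neumann bracketing in $y$ and separation of variables give
\[
\Nn_\Omega(-w^{4/d})\le\sum_Q\sum_in(e_{Q,i})\,,
\]
where $n(e)$ is the number of $m\in\{0,1,2,\ldots\}^3$ with $\pi^2|m|^2<a^2e$.

Attach a unit cube to each such $m$ and recall that $L_{0,3}=1/(6\pi^2)$. We find
\[
n(e)\le L_{0,3}\,a^3\big(\sqrt e+\sqrt3\,\pi/a\big)^3\le(1+1/\ell)^{3/2}L_{0,3}\,a^3\,(e+e_0)^{3/2}\,,
\]
with $e_0=3\pi^2\ell/a^2=3\pi^2\tau/(\ell d)$. Apply Theorem~\ref{Known} on $\R^{d-3}$, with $\gamma=3/2$, to the potential $-(Y_Q+e_0)\mathbf 1_{\omega_Q}$. Since $Y_Q>\tau$ on $\omega_Q$,
\[
\sum_i(e_{Q,i}+e_0)^{3/2}\le L_{3/2,d-3}\int_{\omega_Q}(Y_Q+e_0)^{d/2}dz\le e^{C/\ell}L_{3/2,d-3}\int Y_Q^{d/2}dz\,.
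\]
As $L_{0,3}L_{3/2,d-3}=L_{0,d}$, we have shown that
\[
\Nn_\Omega(-w^{4/d})\le(1+C/\ell)\,L_{0,d}\sum_Q\int a^3\max_{y\in Q}w(y,z)^2\,dz\,.
\]

The embedding $H^2(Q)\subset L^\infty(Q)$ and Poincar\'e's inequality, applied to $w(\cdot,z)$ minus its mean on $Q$, yield
\[
a^3\max_Qw^2\le(1+1/\ell)\int_Qw^2dy+C\ell\int_Q\big(a^2|\nabla_yw|^2+a^4|\nabla_y^2w|^2\big)\,dy\,.
\]
We sum over $Q$, integrate in $z$, and average over all orthonormal frames. By Plancherel's theorem, the averages of $\|\nabla_yw\|_2^2$ and $\|\nabla_y^2w\|_2^2$ are
\[
\frac3d\,\|\nabla w\|_2^2\qquad\mbox{and}\qquad\frac{15}{d(d+2)}\,\|\Delta w\|_2^2\,.
\]
Since $a^2=\ell^2d/\tau$, the lemma follows.\finprf

\subsection{Proof of Theorem \ref{T2} (i)}

By approximation in $L^{d/2}$, it suffices to estimate $\Nn_{\R^d}(-W)$ for $W$ as in Lemma~\ref{Lreg}. Let $d$ be large and set
\[
\sigma=d^{-1/4}(\log d)^{-3/4}\,,\qquad b=\frac\pi{\sqrt{2\sigma}}\,,\qquad\Lambda=\sqrt d\,.
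\]
Take $s$, $u$, $U$ from Lemma~\ref{Lreg}, and put $\phi=\log u$, $v=\sqrt u$.

\smallskip{\sl Step 1: localization.} With the intervals of Section~\ref{S31}, define the bounded open sets
\[
\Omega_j=\{\phi\in J_j\}\,,\qquad\Omega_j'=\{\operatorname{dist}(\phi,J_j)<1\}\,.
\]
Each point lies in at most two of the sets $\Omega_j'$. By averaging, we can choose the shift $\beta$ so that
\begin{equation}\label{overlap}
\sum_j\int_{\Omega_j'}U^{d/2}dx\le\Big(1+\frac{b+2}\Lambda\Big)\int U^{d/2}dx\,.
\end{equation}
Since $\log U=4\phi/(d-4)$, there are numbers $\tau_j>0$ and $h\le C/\sqrt d$ such that
\begin{equation}\label{window}
\tau_j/2<e^{-h}\tau_j\le U\le\tau_j\quad\mbox{on }\Omega_j'\,.
\end{equation}
By \eqref{partition}, the IMS localization error of the partition $\chi_j(\phi)$ is at most $\frac\sigma2|\nabla\phi|^2$. By \eqref{pointwise},
\[
-W-\frac\sigma2\,|\nabla\phi|^2\ge-U+\sigma\Delta\phi+\frac\sigma2\,|\nabla\phi|^2=-U+2\sigma\,\frac{\Delta v}v\,.
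\]
Hence $\Nn_{\R^d}(-W)\le\sum_j\Nn_{\Omega_j}(-U+2\sigma\Delta v/v)$. We now use \eqref{split} with
\[
\kappa=6\sigma\,,\qquad\delta=\frac{2\log d}d\,,\qquad\varepsilon=\frac{\kappa\,\delta}{1-\kappa}\,.
\]
Since $(1-\kappa)(1+\varepsilon)+\kappa(1-\delta)=1$, we obtain
\begin{equation}\label{twoparts}
\Nn_{\R^d}(-W)\le\sum_j\Nn_{\Omega_j}\big(-(1+\varepsilon)U\big)+\sum_j\Nn_{\Omega_j}\Big(\frac13\,\frac{\Delta v}v-(1-\delta)U\Big).
\end{equation}

{\sl Step 2: the second sum.} Apply \eqref{heat} on $\Omega_j$ with the function $v$ and with $t=d/(2(1-\delta)\tau_j)$. The term $\Delta v/v$ cancels. With $r=U/\tau_j$, the $j$-th term of the second sum is therefore at most
\[
(4\pi t)^{-\frac d2}\int_{\Omega_j}e^{t(1-\delta)U}dx=(1-\delta)^{\frac d2}\Big(\frac e{2\pi d}\Big)^{\frac d2}\int_{\Omega_j}U^{\frac d2}\,e^{\frac d2(r-1-\log r)}\,dx\,.
\]
By \eqref{window}, $r-1-\log r\le h^2/2\le C/d$. By Stirling's formula, $(e/(2\pi d))^{d/2}\le C\sqrt d\,L_{0,d}$. Finally $(1-\delta)^{d/2}\le1/d$. In view of \eqref{energy}, the second sum in \eqref{twoparts} is at most
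\[
C\,d^{-1/2}\,L_{0,d}\int W^{d/2}dx\,.
\]

{\sl Step 3: the first sum.} Let $\zeta_j:\R\to[0,1]$ be smooth, equal to $1$ on $J_j$, supported within distance $1/2$ of $J_j$, and with $|\zeta_j'|+|\zeta_j''|\le C$. The function $u_j=\zeta_j(\phi)\,u$ is supported in $\Omega_j'$ and satisfies
\[
|\nabla u_j|\le C\,|\nabla u|\,,\qquad|\Delta u_j|\le C\,\big(|\Delta u|+|\nabla u|^2/u\big)\,.
\]
Put $w=(1+\varepsilon)^{d/4}\tau_ju_j$. Since $Uu=U^{d/4}$, \eqref{window} shows that $w^{4/d}\ge(1+\varepsilon)U>\tau_j/2$ on $\Omega_j$, and that $\tau_j^2u_j^2\le e^{2h}U^{d/2}$.

We apply Lemma~\ref{Lbr} with $\tau=\tau_j/2$, sum over $j$, and use \eqref{quartic}, \eqref{overlap} and \eqref{window}. For any $\ell\ge1$, the first sum in \eqref{twoparts} is at most $(1+\varepsilon)^{d/2}(1+C/\ell)\,L_{0,d}$ times
\[
e^{2h}\Big(1+\frac{b+2}\Lambda\Big)\int U^{d/2}dx+C_1\ell^3\int U|\nabla u|^2dx+C_1\ell^5\int|\Delta u|^2dx\,,
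\]
where $C_1\ge1$ is an absolute constant. Choose $\ell=(s/C_1)^{1/3}$, which exceeds $1$ for large $d$. Then $C_1\ell^3=s$ and $C_1\ell^5\le s^2$, so \eqref{energy} absorbs both derivative terms. Altogether,
\[
R_{0,d}\le(1+\varepsilon)^{\frac d2}\Big(1+\frac C\ell\Big)\,e^{2h}\Big(1+\frac{b+2}\Lambda\Big)+\frac C{\sqrt d}\,.
\]
Both $\varepsilon d\le C\sigma\log d$ and $1/\ell\le C(\sigma d)^{-1/3}$ are $O((\log d/d)^{1/4})$. The remaining errors, $h=O(d^{-1/2})$ and $b/\Lambda=O((\log d/d)^{3/8})$, are smaller. This completes the proof.\finprf

\subsection{Examples}

\noindent\underline{\sl Example 1.} Let $\Omega\subset\R^d$ be any open set of finite measure. Taking $V=-\lambda\mathbf 1_\Omega$, we find that the number of Dirichlet eigenvalues of $-\Delta$ on $\Omega$ below $\lambda$ is at most
\[
\Big(1+C\,(\log d/d)^{1/4}\Big)\,L_{0,d}\,|\Omega|\,\lambda^{d/2}\qquad\mbox{for all }\lambda>0\,.
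\]
P\'olya's conjecture is this bound with the factor $1$. The inequalities of Berezin and of Li and Yau \cite{Berezin,LiYau} give the factor $(1+2/d)^{d/2}$, which tends to $e$; see \cite{WX} for a recent refinement.

\medskip\noindent\underline{\sl Example 2.} The potentials $-\mu\,(1+|x|^2)^{-2}$ of Glaser, Grosse and Martin \cite{GGM} correspond to constant potentials on the sphere. They give
\[
R_{0,d}\ge\Big(1-\frac1y\Big)^{-\frac d2}\,\prod_{j=1}^{d-1}\Big(1+\frac{j-d/2}y\Big)\,,\qquad y=\frac d2,\ \frac d2+1,\ \ldots
\]
For $y$ close to $d^2/6$, the right side is $1+\frac3{2d}+O(d^{-2})$. So the true order of $R_{0,d}-1$ lies between $1/d$ and $(\log d/d)^{1/4}$.

\medskip\noindent\underline{\sl Example 3.} The Fermi-Dirac function $F(s)=\log(1+e^{-s})$ is among the examples of \cite{DFLP}. It is not the Laplace transform of a nonnegative function, since $F'''$ changes sign. It is convex, so Theorem~\ref{T2}~(ii) applies to it.

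\section{Interpolation inequalities}\label{S4}

Consider a finite family $(\psi_i)$ of Lipschitz functions with compact support in $\R^d$. We call it {\sl suborthonormal\/} if $\sum_i|(\psi_i,f)|^2\le\|f\|_2^2$ for all $f\in L^2(\R^d)$. This includes orthonormal systems with occupation numbers in $[0,1]$. Define
\[
K=\sum_i\int|\nabla\psi_i|^2dx\,,\qquad\rho=\sum_i|\psi_i|^2\,,\qquad N=\int\rho\,dx\,.
\]
For $S\subset\{1,\ldots,d\}$, let $\nabla_S$ and $\Delta_S$ act on the coordinates in $S$, and set
\[
\E[\rho]=k_d\int\rho^{1+\frac2d}dx\,,\qquad k_d=\frac d{d+2}\,L_{0,d}^{-2/d}\,,\qquad I_S[\rho]=\int|\nabla_S\sqrt\rho|^2dx\,.
\]
We write $I[\rho]$ when $S=\{1,\ldots,d\}$. By the Cauchy-Schwarz inequality, $I[\rho]\le K$.

For $0\le\rho\in L^1\cap L^\infty\cap H^1$ and $c>0$, we have the dual formulas
\begin{align}
c^{-2/d}\,\E[\rho]&=\sup_{0\le Y\in C_c}\int\big(Y\rho-c\,L_{1,d}\,Y^{1+\frac d2}\big)\,dx\,,\label{dual1}\\
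I_S[\rho]&=\sup_{\phi\in C_c^\infty}\ -\int\rho\,\big(\Delta_S\phi+|\nabla_S\phi|^2\big)\,dx\,.\label{dual2}
\end{align}
The second is the Donsker-Varadhan formula \cite{DV}. To check it, integrate by parts and let $\phi$ approach $\frac12\log(1+\rho/\eta)$ in $H^1$, with $\eta\to0$. It shows that $I_S$ is convex, so that it does not increase under convolution with a probability measure.

\begin{thm}\label{T4}
For $d\ge5$ and every suborthonormal family,
\[
K\ge\Big(1-C\,\frac{\log d}{d^2}\Big)\,\E[\rho]\,.
\]
\end{thm}

We need the operator-valued form of \eqref{LT}. If $B(y)$, $y\in\R^4$, is a measurable family of nonnegative compact operators on a Hilbert space, then
\begin{equation}\label{opval}
\tr\big(-\Delta_y-B(y)\big)_-\le c_*\,L_{1,4}\int_{\R^4}\tr B(y)^3\,dy\,.
\end{equation}
This holds with $c_*=2$ by \cite{HLW}, which is enough for Theorem~\ref{T4}. It holds with $c_*=2/\sqrt3$ by \cite{RS} and \cite{LW}.

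\begin{lemma}\label{Lfib}
Let $d\ge5$ and $s>0$, and let $S$ have four elements. For every suborthonormal family,
\begin{align}
K&\ge c_*^{-2/d}\,\E[\rho]+\tfrac16\,I_{S^c}[\rho]\,,\label{rough}\\
K+\frac N{2s}&\ge\E[e^{s\Delta_S}\rho]+\tfrac16\,I_{S^c}[e^{s\Delta_S}\rho]\,.\label{husimi}
\end{align}
\end{lemma}

\proof Write $x=(y,z)$, where $y\in\R^4$ collects the coordinates in $S$. For $Y$ and $\phi$ as in \eqref{dual1} and \eqref{dual2}, consider on $L^2(\R^{d-4})$ the operators
\[
A(y)=-\Delta_z+\tfrac16\big(\Delta_z\phi+|\nabla_z\phi|^2\big)-Y\,.
\]
By Theorem~\ref{T3} with $u=e^{\phi(y,\cdot)}$, and since $L_{1,4}L_{3,d-4}=L_{1,d}$,
\begin{equation}\label{fibre}
L_{1,4}\int\tr A(y)_-^3\,dy\le L_{1,d}\int Y^{1+\frac d2}dx\,.
\end{equation}
We have $\sum_i(\psi_i,(-\Delta_y+A(y))\psi_i)\ge-\tr(-\Delta_y-A(y)_-)_-$. Using \eqref{opval} and \eqref{fibre}, and optimizing over $Y$ and $\phi$, we get \eqref{rough}.

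For \eqref{husimi} we use coherent states, as in \cite{Berezin,Lieb}, but in the variable $y$ only. Let $g(y)^2=(4\pi s)^{-2}e^{-|y|^2/4s}$, so that $\|g\|_2=1$ and $\|\nabla g\|_2^2=1/(2s)$. For $q,\xi\in\R^4$, the functions
\[
\psi_i^{q,\xi}(z)=\int g(y-q)\,e^{-\mathrm i\,\xi\cdot y}\,\psi_i(y,z)\,dy
\]
are suborthonormal in $L^2(\R^{d-4})$. Therefore
\[
\sum_i\big(\psi_i^{q,\xi},(|\xi|^2+A(q))\,\psi_i^{q,\xi}\big)\ge-\tr\big(|\xi|^2+A(q)\big)_-\,.
\]
Integrate with respect to $(2\pi)^{-4}dq\,d\xi$. By Plancherel's theorem, the left side becomes
\[
K+\frac N{2s}+\int\Big(\tfrac16\big(\Delta_z\phi+|\nabla_z\phi|^2\big)-Y\Big)\,e^{s\Delta_S}\rho\;dx\,.
\]
The right side becomes $-L_{1,4}\int\tr A(q)_-^3\,dq$. We conclude by \eqref{fibre}, \eqref{dual1} and \eqref{dual2}.\finprf

Inequality \eqref{husimi} has the sharp constant, but it concerns a smoothed density. Its gradient term controls the cost of smoothing in four other directions. This allows an induction on the smoothing time.

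\begin{lemma}\label{Lscale}
Let $d\ge5$. If a suborthonormal family satisfies $\rho\le M$, and $\tau=k_dM^{2/d}$, then
\[
K\ge\E[\rho]-C\,\frac{\log d}{d^2}\,\tau N\,.
\]
\end{lemma}

\proof We may assume that $K\le\E[\rho]$, and then $K\le\tau N$. Consider a density $0\le r\le M$ and a set $T$ of coordinates. Along the flow $r_t=e^{t\Delta_T}r$,
\[
-\frac d{dt}\,\E[r_t]=\frac{8k_d}d\Big(1+\frac2d\Big)\int r_t^{2/d}\,|\nabla_T\sqrt{r_t}|^2dx\,.
\]
Since $r_t\le M$ and $I_T[r_t]\le I_T[r]$, it follows that
\begin{equation}\label{flow}
0\le\E[r]-\E[e^{t\Delta_T}r]\le C\,\frac{\tau t}d\,I_T[r]\,.
\end{equation}

Let $D_S(s)=\E[\rho]-\E[e^{s\Delta_S}\rho]$, and let $D(s)$ be its average over all sets $S$ with four elements. By \eqref{husimi} and $K\le\E[\rho]$,
\begin{equation}\label{fisher}
I_{S^c}[e^{s\Delta_S}\rho]\le6\,D_S(s)+3N/s\,.
\end{equation}
Let $T\subset S^c$ have four elements. Using first the left and then the right inequality in \eqref{flow},
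\[
D_T(2s)\le\E[\rho]-\E[e^{s\Delta_S}e^{2s\Delta_T}\rho]\le D_S(s)+C\,\frac{\tau s}d\,I_T[e^{s\Delta_S}\rho]\,.
\]
Averaging over $T$ turns $I_T$ into $\frac4{d-4}I_{S^c}$. We then use \eqref{fisher} and average over $S$, to get
\[
D(2s)\le\Big(1+\frac{C\tau s}{d^2}\Big)D(s)+\frac{C\tau N}{d^2}\,.
\]

We iterate this along $s_k=2^k/\tau$, up to the index $n$ with $d^2\le2^n<2d^2$. At the first step, \eqref{flow} and $I[\rho]\le K\le\tau N$ give $D(s_0)\le C\tau N/d^2$. The product of the factors $1+C2^k/d^2$, $k<n$, is bounded by an absolute constant. Hence $D(s_n)\le C\,n\,\tau N/d^2$. Finally, \eqref{husimi} averaged over $S$ gives
\[
K\ge\E[\rho]-D(s_n)-\frac N{2s_n}\,,
\]
and the lemma follows since $n\le C\log d$.\finprf

\noindent{\sl Proof of Theorem \ref{T4}.\/} Assume again that $K\le\E[\rho]$. Averaging \eqref{rough} over $S$ gives
\begin{equation}\label{apriori}
K\ge c_*^{-2/d}\,\E[\rho]+\frac{d-4}{6d}\,I[\rho]\,,
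\end{equation}
and so $I[\rho]\le C\,\E[\rho]/d$.

Take the partition of Section~\ref{S31} with $\Lambda=d$ and $b=1$. For each $j$, the family $(\chi_j(\log\rho)\,\psi_i)_i$ is Lipschitz and suborthonormal. Denote its kinetic energy, density and mass by $K_j$, $\rho_j$ and $N_j$. Lemma~\ref{Lscale} applies to it with $M_j=\exp(\sup J_j)$; let $\tau_j=k_dM_j^{2/d}$. Since $M_j^{2/d}\le C\rho^{2/d}$ wherever $\rho_j>0$, we have $\sum_j\tau_jN_j\le C\,\E[\rho]$.

Let $P=\{\log\rho\in O\}$. By \eqref{partition}, and because $\sum_j\chi_j^{2+4/d}\ge2^{-2/d}$,
\begin{align*}
\sum_jK_j&=K+\pi^2\int_P|\nabla\sqrt\rho|^2dx\,,\\
\sum_j\E[\rho_j]&\ge\E[\rho]-(1-2^{-2/d})\,k_d\int_P\rho^{1+\frac2d}dx\,.
\end{align*}
Each point with $\rho>0$ lies in $P$ for a proportion $1/d$ of the shifts. Summing Lemma~\ref{Lscale} over $j$ and averaging over the shift, we obtain
\[
K\ge\E[\rho]-C\,\frac{\log d}{d^2}\,\E[\rho]-\frac{\pi^2}d\,I[\rho]-\frac C{d^2}\,\E[\rho]\,.
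\]
Since $I[\rho]\le C\,\E[\rho]/d$, this proves the theorem.\finprf

\noindent{\sl Proof of Theorem \ref{T2} (ii).\/} Let $d$ be so large that $\eta=C\log d/d^2<1/2$. For any finite orthonormal family in $C_c^\infty(\R^d)$, Theorem~\ref{T4} and Young's inequality, as in \eqref{dual1}, give
\[
K+\int V\rho\,dx\ge(1-\eta)\,\E[\rho]-\int V_-\,\rho\,dx\ge-(1-\eta)^{-\frac d2}L_{1,d}\int V_-^{1+\frac d2}dx\,.
\]
Hence $R_{1,d}\le(1-\eta)^{-d/2}\le1+C\log d/d$.\finprf

The gradient term also shows that the first bound in \eqref{records} is not optimal in any dimension $d\ge5$.

\begin{corollary}
For every $d\ge5$, $R_{1,d}<2/\sqrt3$.
\end{corollary}

\proof By \cite{Nam}, for each $\eta>0$ there is a constant $C_{d,\eta}$ such that $K\ge(1-\eta)\,\E[\rho]-C_{d,\eta}\,I[\rho]$. Take $c_*=2/\sqrt3$ and $1-\eta>c_*^{-2/d}$. The convex combination with \eqref{apriori} that eliminates $I[\rho]$ gives $K\ge c\,\E[\rho]$ with $c>c_*^{-2/d}$. As in the previous proof, $R_{1,d}\le c^{-d/2}<c_*$.\finprf

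Our last statement is the dual form of \eqref{heat}. Without the gradient term, it is the logarithmic Sobolev inequality for systems of \cite{DFLP}.

\begin{corollary}
Let $d\ge1$, let $(\psi_i)$ be a finite orthonormal family in $C_c^\infty(\R^d)$, let $\nu_i\ge0$, and put $\rho=\sum_i\nu_i|\psi_i|^2$. Then
\[
\int\Big(\rho\log\rho+\frac d2\log(4\pi)\,\rho+\frac13\,|\nabla\sqrt\rho|^2\Big)dx\le\sum_i\nu_i\log\nu_i+\sum_i\nu_i\int|\nabla\psi_i|^2dx\,.
\]
\end{corollary}

\proof For $\eta>0$ and $\phi\in C_c^\infty(\R^d)$, define $U$ by $e^{-U}=(4\pi)^{d/2}(\rho+\eta\,e^{-|x|^2})$. Let $V=U+\frac13q_\phi$ and $m_i=(\psi_i,(-\Delta+V)\psi_i)$. By Young's inequality, Peierls' inequality and \eqref{heat} with $u=e^\phi$,
\[
\sum_i(\nu_i\log\nu_i-\nu_i+\nu_im_i)\ge-\sum_ie^{-m_i}\ge-\int\big(\rho+\eta\,e^{-|x|^2}\big)\,dx\,.
\]
Let $\eta\to0$ and optimize over $\phi$ with \eqref{dual2}.\finprf

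\noindent{\bf Remark. }{\sl The term $N/(2s)$ in \eqref{husimi} and the error from the overlaps in the localization do not vanish for densities that are almost constant. This is why the argument stops short of $R_{1,d}=1$. A proof of the conjecture along these lines would require errors bounded by a small multiple of $I[\rho]$, which the gradient correction could then absorb.}

\end{document}
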